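\documentclass[11pt, a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\Stab}{\operatorname{Stab}}

\title[Cubulating Distorted Hyperbolic Subgroups]{Cubulations and Quasi-convex Splittings of Distorted Hyperbolic Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperbolic subgroup of a cocompactly cubulated hyperbolic group is cocompactly cubulated, and hence virtually compact special, however distorted it may be. Quasi-convex splittings and hierarchies pass to hyperbolic subgroups in the same generality. We also show that cocompactness in Agol's theorem can be replaced by acylindricity: a hyperbolic group is virtually compact special if it acts properly on a uniformly locally finite CAT(0) cube complex in which distant hyperplanes have finite or virtually cyclic common stabiliser.
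\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a hyperbolic group that is \emph{cubulated}, meaning that it acts properly and cocompactly on a CAT(0) cube complex $X$. By Agol's theorem \cite{Agol13} the group $G$ is virtually compact special, and it therefore has a finite index subgroup with a quasi-convex hierarchy \cite{Wise21}.

Now let $H$ be a hyperbolic subgroup of $G$. If $H$ is quasi-convex then it acts cocompactly on a convex subcomplex of $X$ \cite{Haglund08, SageevWise15}, and so it inherits all of this structure. If $H$ is distorted then there is no such subcomplex. The stabilisers in $H$ of hyperplanes may be infinitely generated, and there need not even be a Cannon--Thurston map $\partial H\to\partial G$ \cite{BakerRiley13}. One may still ask whether $H$ has a cubulation of its own.

The closest result that we know of is due to Cohen \cite[Corollary~1.6]{Cohen}, who proved that if $G$ has a quasi-convex hierarchy whose edge groups are \emph{locally quasi-convex}, then $H$ has a quasi-convex hierarchy. This covers one-relator groups with acylindrical Magnus hierarchies, where the edge groups are free. Cohen uses the Dunwoody--Sageev resolution \cite{DunwoodySageev99} to make the edge groups of $H$ finitely generated, after which the hypothesis makes them quasi-convex. The hypothesis is restrictive, and fails as soon as an edge group contains the fundamental group of a closed hyperbolic $3$-manifold. Our main theorem removes it.

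\begin{theorem}\label{thm:main}
Let $G$ be a hyperbolic group and let $H$ be any hyperbolic subgroup of $G$.
\begin{enumerate}[(a)]
\item If $G$ is cubulated then so is $H$. If $G$ is virtually compact special then so is $H$.
\item If $G$ acts on a tree $T$ with quasi-convex edge stabilisers, then the action of $H$ on a minimal $H$-invariant subtree of $T$ is dominated by a quasi-convex splitting of $H$.
\item If $G$ has a quasi-convex hierarchy of length at most $n$ then so does $H$.
\end{enumerate}
\end{theorem}

Part (a) applies, for example, to all hyperbolic subgroups of hyperbolic right-angled Coxeter groups, and of uniform arithmetic lattices of simplest type in $\mathrm{SO}(n,1)$ \cite{BHW11}. It also transfers to $H$ several properties that do not pass to subgroups for formal reasons.

\begin{corollary}\label{cor:sep}
Let $G$ be hyperbolic and virtually compact special. Then every hyperbolic subgroup $H$ of $G$ is conjugacy separable, and every quasi-convex subgroup of $H$ is separable in $H$. If $G$ has virtual cohomological dimension at most two, then every finitely presented subgroup of $G$ is virtually compact special.
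\end{corollary}

Behind Theorem~\ref{thm:main} is a fact about intersections. If $K$ is quasi-convex in $G$ then it has finite height \cite{GMRS98}, and so $H\cap K$ has finite height in $H$. A question of Swarup \cite{BestvinaList}, whose finitely generated form appears as a hypothesis in \cite{Cohen}, asks whether finite height forces quasi-convexity. Mitra \cite{Mitra04} gave a positive answer for edge groups that are quasi-convex in hyperbolic vertex groups. We give one for all subgroups of the form $H\cap K$. Here the ambient group need not be hyperbolic, provided that $K$ is Morse (see Definition~\ref{def:morse}).

\begin{theorem}\label{thm:intersection}
Let $G$ be a finitely generated group, $H\leq G$ a hyperbolic subgroup and $K\leq G$ a Morse subgroup. Then $H\cap K$ is an ascending union of subgroups that are quasi-convex in $H$. In particular, if $H\cap K$ is finitely generated then it is quasi-convex in $H$.
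\end{theorem}

Theorem~\ref{thm:main}(a) also settles a case of the following problem of Jankiewicz and Wise.

\begin{question}\cite[Problem~1]{JankiewiczWise}\label{q:JW}
Must a hyperbolic group that acts freely on a CAT(0) cube complex also admit a free and cocompact action on one?
\end{question}

Our methods give a positive answer in many situations where there is no ambient group at all. The relevant hypothesis is a weak form of acylindricity on hyperplanes, a notion studied by Genevois \cite{Genevois} and by Beeker and Lazarovich \cite{BeekerLazarovich}. We call a group \emph{elementary} if it is finite or virtually infinite cyclic.

\begin{definition}\label{def:acyl}
An action of a group $H$ on a CAT(0) cube complex is \emph{almost acylindrical on hyperplanes} if there is an integer $k\geq 1$ such that $\Stab_H(W)\cap\Stab_H(W')$ is elementary whenever the hyperplanes $W$ and $W'$ are separated by at least $k$ hyperplanes.
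\end{definition}

\begin{theorem}\label{thm:acyl}
Let $H$ be a hyperbolic group acting properly on a uniformly locally finite CAT(0) cube complex, and assume that the action is almost acylindrical on hyperplanes. Then $H$ is cubulated, and hence virtually compact special. Moreover, every finitely generated hyperplane stabiliser of the given action is quasi-convex in $H$.
\end{theorem}

Every proper cocompact action of a hyperbolic group on a CAT(0) cube complex satisfies these hypotheses, so they characterise cubulated hyperbolic groups. No finite generation or quasi-convexity is assumed of the stabilisers. This complements the theorem of Groves and Manning \cite{GrovesManning23}, which relaxes the properness in Agol's theorem and keeps the cocompactness. We record three special cases.

\begin{corollary}\label{cor:cases}
A hyperbolic group $H$ is cubulated if any one of the following holds.
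\begin{enumerate}[(a)]
\item $H$ acts properly on a uniformly locally finite, Gromov hyperbolic CAT(0) cube complex.
\item $H$ acts properly on a uniformly locally finite CAT(0) cube complex with finitely many orbits of hyperplanes, and every hyperplane stabiliser has finite height in $H$.
\item $H$ is a subgroup of a cubulated group that is hyperbolic relative to virtually abelian subgroups.
\end{enumerate}
\end{corollary}

All of the proofs rest on one counting argument. We call a finite subset of $H$ a \emph{cluster} if it cannot be divided into two parts whose geodesic hulls are far apart. The geodesics from a point $z$ in the hull of a cluster to the cluster itself branch at a definite exponential rate, so any set that intercepts all of them far from $z$ is large. On the other hand, a path that approaches a Morse subgroup $K$ from far away can first come close to $K$ in only a small number of places. Hence a cluster near $K$ has its whole hull near $K$. This lets us divide the walls that $H$ inherits from a cube complex or a tree into quasi-convex pieces.

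We do not answer Question~\ref{q:JW} in full, nor for arbitrary hyperbolic subgroups of right-angled Artin groups. Section~\ref{sec:relax} explains where the method stops.

\section{Preliminaries -- Hyperbolic Groups and Cube Complexes}
We refer to \cite{BH} for background. Throughout, $H$ is a hyperbolic group with a finite symmetric generating set $\Sigma$, simplicial Cayley graph $\Gamma$ and word metric $d$. As $H$ is finitely presented, we may choose $\Sigma$ so that $\Gamma$ becomes simply connected when a disc is attached to each triangle. We use this in the following form.
\begin{itemize}
\item[($*$)] If $c\colon E(\Gamma)\to\Z/2$ sums to zero on every triangle, then there is a function $\chi\colon H\to\Z/2$ with $c(xy)=\chi(x)+\chi(y)$ for every edge $xy$.
\end{itemize}
A subset of $H$ is \emph{connected} if it spans a connected subgraph of $\Gamma$. Given $L\leq H$, a subset of $H$ is \emph{$L$-finite} if it lies in finitely many right cosets $Lx$, or equivalently in a bounded neighbourhood of $L$.

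Write $(x\cdot y)_z=\frac12(d(z,x)+d(z,y)-d(x,y))$. We fix an integer $\delta\geq1$ such that
\begin{equation}\label{eq:hyp}
(x\cdot y)_z\geq\min\{(x\cdot w)_z,(w\cdot y)_z\}-\delta\qquad\text{for all }w,x,y,z\in H,
\end{equation}
and such that each vertex on a side of a geodesic triangle is within $\delta$ of a vertex on another side.

\begin{definition}
The \emph{hull} of $S\subseteq H$ is the set $\Hull(S)$ of vertices of $\Gamma$ that lie on a geodesic with both endpoints in $S$. A subgroup $Q\leq H$ is \emph{quasi-convex} if $\Hull(Q)$ is $Q$-finite.
\end{definition}

A subgroup is quasi-convex if and only if it is finitely generated and undistorted, and it is then hyperbolic. Since every orbit of $Q$ is at finite Hausdorff distance from $Q$, we have the following criterion.

\begin{lemma}\label{lem:qc}
If $Q\leq H$ preserves a non-empty set $S\subseteq H$ and $\Hull(S)$ is $Q$-finite, then $Q$ is quasi-convex.
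\end{lemma}

We will need two further standard estimates.

\begin{lemma}\label{lem:hull}
If $x$ lies on a geodesic from $a$ to $b$, then for all $s,z\in H$,
\[\min\{(s\cdot a)_z,(s\cdot b)_z\}-2\delta\leq(s\cdot x)_z\leq\max\{(s\cdot a)_z,(s\cdot b)_z\}+2\delta.\]
\end{lemma}
\begin{proof}
The triangle inequality gives $(a\cdot x)_z\geq(a\cdot b)_z$, so the lower bound follows from two applications of \eqref{eq:hyp}. The upper bound follows by exchanging $s$ and $z$, since $(s\cdot y)_z+(z\cdot y)_s=d(s,z)$ for all $y$.
\end{proof}

\begin{lemma}\label{lem:elementary}
There is a constant $M_0$ such that, for all $n\geq1$, every elementary subgroup of $H$ has at most $M_0n$ elements of length at most $n$.
\end{lemma}
\begin{proof}
The orders of finite subgroups of $H$ are bounded by some $N$, and there is $\tau>0$ such that $d(1,g^i)\geq\tau|i|$ for all $i\in\Z$ and all $g\in H$ of infinite order \cite[Section~III.$\Gamma$.3]{BH}. An infinite elementary subgroup maps onto $\Z$ or $D_\infty$ with finite kernel, so it has an infinite cyclic subgroup of index at most $2N$. Each coset of this subgroup has at most $4n/\tau+1$ elements of length at most $n$.
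\end{proof}

\subsection{Morse Subgroups and Quasi-Convex Splittings}
\begin{definition}\label{def:morse}
A subgroup $K$ of a finitely generated group $G$ is \emph{Morse} if every quasi-geodesic with endpoints in $K$ stays in a neighbourhood of $K$ whose radius depends only on the quasi-geodesic constants. It has \emph{finite height} if there is $n$ such that $\bigcap_{i=1}^n g_iKg_i^{-1}$ is finite whenever the cosets $g_1K,\dots,g_nK$ are distinct.
\end{definition}

In a hyperbolic group the Morse subgroups are exactly the quasi-convex ones. In general we use the following result of Arzhantseva, Cashen, Gruber and Hume.

\begin{theorem}\cite[Theorem~1.4]{ACGH17}\label{thm:ACGH}
Let $K$ be a Morse subgroup of $G$, let $d_G$ be a word metric on $G$, and let $\pi\colon G\to K$ send each element to a nearest point of $K$. There is a function $\rho$, with $\rho(t)/t\to0$ as $t\to\infty$, such that $d_G(\pi(x),\pi(y))\leq\rho(d_G(x,K))$ whenever $d_G(x,y)\leq d_G(x,K)$.
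\end{theorem}

All actions on trees are simplicial and without inversions. As in \cite{Cohen}, an action on $T'$ \emph{dominates} an action on $T$ if there is a surjective equivariant graph morphism $T'\to T$.

\begin{definition}
A \emph{quasi-convex splitting} of a hyperbolic group is an action on a tree with finitely many orbits of edges and quasi-convex edge stabilisers. A hyperbolic group has a \emph{quasi-convex hierarchy} of length $0$ if it is finite. It has one of length at most $n\geq1$ if it has a quasi-convex splitting, possibly trivial, whose vertex stabilisers have quasi-convex hierarchies of length at most $n-1$.
\end{definition}

This makes sense because of the following lemma of Bowditch.

\begin{lemma}\cite[Proposition~1.2]{Bowditch98}\label{lem:bowditch}
The vertex stabilisers of a quasi-convex splitting are quasi-convex, and hence hyperbolic.
\end{lemma}

\subsection{Cube Complexes and Walls}
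Let $X$ be a CAT(0) cube complex. The distance $d_X(y,y')$ between two vertices in the $1$-skeleton is the number of hyperplanes that separate them. For a hyperplane $W$ we write $d_X(y,W)$ for the distance from $y$ to the carrier of $W$. A shortest path from $y$ to the carrier crosses exactly the hyperplanes that separate $y$ from $W$, once each. We call $X$ \emph{uniformly locally finite} if its vertex degrees are bounded by some $q$. In that case at most $q$ hyperplanes can pairwise cross, and at most $(q+1)^{r+1}$ hyperplanes lie within distance $r$ of a given vertex.

A \emph{wall} in $H$ is a partition of $H$ into two non-empty sets. An edge of $\Gamma$ \emph{crosses} the wall if its endpoints lie in different parts. We build cubulations using the following theorem of Sageev \cite{Sageev97}, in the form given by Hruska and Wise.

\begin{theorem}\cite[Theorems~1.1 and~1.4]{HruskaWise14}\label{thm:sageev}
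Let $\Omega$ be an $H$-invariant set of walls in $H$ with finitely many orbits. Assume that each wall in $\Omega$ is preserved by a quasi-convex subgroup that has finitely many orbits on the edges crossing it. Then $H$ acts cocompactly on the CAT(0) cube complex dual to $\Omega$. The action is proper if the number of walls separating $1$ from $h$ tends to infinity with $d(1,h)$.
\end{theorem}

Finally, a group is \emph{virtually compact special} if some finite index subgroup is the fundamental group of a compact special cube complex \cite{HaglundWise08}. Such a subgroup is cubulated, and Agol's theorem gives a converse.

\begin{theorem}\cite[Theorem~1.1]{Agol13}\label{thm:agol}
Every cubulated hyperbolic group is virtually compact special.
\end{theorem}

\section{Actions with Cluster-Convex Stabilisers}
We now introduce a weakening of quasi-convexity that can hold for infinitely generated subgroups. We will verify it for the stabilisers in our theorems, and show that it suffices to produce cubulations and quasi-convex splittings.

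\subsection{Clusters}
\begin{definition}
A non-empty finite set $S\subseteq H$ is a \emph{cluster} if $d(\Hull(P),\Hull(P'))\leq1$ for every partition of $S$ into two non-empty sets $P$ and $P'$. A subgroup $L\leq H$ is \emph{cluster-convex} if, for every $L$-finite set $S\subseteq H$, the union of the hulls of all clusters contained in $S$ is $L$-finite.
\end{definition}

Every non-empty finite connected set is a cluster. If $S_1$ and $S_2$ are clusters whose hulls are at distance at most $1$, then $S_1\cup S_2$ is a cluster, since a partition of the union either divides one of the $S_i$ or has $S_1$ and $S_2$ as its parts.

It follows that on any set $S\subseteq H$, lying in a common cluster contained in $S$ is an equivalence relation. We call its classes the \emph{blocks} of $S$, and we write $S^+$ for the union of their hulls.

\begin{lemma}\label{lem:blocks}
Let $S\subseteq H$.
\begin{enumerate}
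\item The hulls of distinct blocks of $S$ are at distance at least $2$.
\item Assume that $L$ is cluster-convex and that $S$ is $L$-invariant and $L$-finite. Then $S^+$ is $L$-finite. The stabiliser $L_B$ in $L$ of a block $B$ has finitely many orbits on $\Hull(B)$, and is quasi-convex in $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every finite subset of a block $B$ lies in a cluster contained in $B$, so $\Hull(B)$ is the union of the hulls of these clusters. If two clusters in $S$ have hulls at distance at most $1$, then their union is a cluster and they lie in the same block. This proves (1), and shows that $S^+$ is $L$-finite in (2).

The group $L$ permutes the blocks. By (1), an element of $L$ that takes one point of $\Hull(B)$ to another belongs to $L_B$. Hence $\Hull(B)$ is $L_B$-finite, and Lemma~\ref{lem:qc} applies.
\end{proof}

\begin{corollary}\label{cor:union}
A cluster-convex subgroup $L\leq H$ is an ascending union of quasi-convex subgroups of $H$. If $L$ is finitely generated then it is quasi-convex.
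\end{corollary}
\begin{proof}
Let $B_r$ be the block containing $1$ of the $r$-neighbourhood of $L$. An element $g\in L$ preserves $B_r$ if and only if $g\in B_r$, so $L_{B_r}=L\cap B_r$. These subgroups are quasi-convex and increase with $r$. They exhaust $L$ because the ball of radius $r$ about $1$ is connected, and therefore lies in $B_r$.
\end{proof}

The next lemma is our main tool. It is a coarse form of Kraft's equality for binary trees, and its proof follows the usual argument that uniformly perfect sets have positive Hausdorff dimension (compare \cite{JarviVuorinen96}). Set $\ell=10\delta$.

\begin{lemma}\label{lem:kraft}
Let $S$ be a cluster and let $z\in\Hull(S)$. For each $s\in S$ choose a vertex $a(s)$ on a geodesic from $z$ to $s$, and let $A=\{a(s):s\in S\}$. Then
\[\sum_{a\in A}2^{-d(z,a)/\ell}\geq\frac12.\]
\end{lemma}
\begin{proof}
All Gromov products in this proof are based at $z$. We first show that geodesics from $z$ to $S$ branch regularly.

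\begin{claim}\label{claim:branch}
If $s\in S$ and $\delta<t<d(z,s)-5\delta$, then some $s'\in S$ satisfies $t\leq(s\cdot s')\leq t+5\delta$.
\end{claim}

Otherwise $S$ is the disjoint union of
\[P=\{u\in S:(s\cdot u)<t\}\quad\text{and}\quad P'=\{u\in S:(s\cdot u)>t+5\delta\}.\]
We have $s\in P'$. The point $z$ lies on a geodesic between some $b,b'\in S$, so $(b\cdot b')=0$, and by \eqref{eq:hyp} one of $b,b'$ lies in $P$. By Lemma~\ref{lem:hull}, the $1$-Lipschitz function $x\mapsto(s\cdot x)$ is less than $t+2\delta$ on $\Hull(P)$ and greater than $t+3\delta$ on $\Hull(P')$. These hulls are therefore at distance greater than $1$, which is impossible in a cluster. This proves the claim.

For $A'\subseteq A$ write $\mu(A')=\sum_{a\in A'}2^{-d(z,a)/\ell}$, and suppose that $\mu(A)<1/2$. For $s\in S$ and an integer $i\geq0$ put
\[A_i(s)=\{a(u):u\in S,\ (s\cdot u)\geq i\ell\}.\]
Call the pair $(i,s)$ \emph{light} if $d(z,s)\geq i\ell$ and $\mu(A_i(s))<2^{-i-1}$. Every pair $(0,s)$ is light. As $S$ is finite, there is a light pair $(i,s)$ with $i$ maximal. Lightness implies that
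\begin{equation}\label{eq:deep}
d(z,a)>(i+1)\ell\qquad\text{for all }a\in A_i(s).
\end{equation}
Since $a(s)\in A_i(s)$ we obtain $d(z,s)>(i+1)\ell$, so Claim~\ref{claim:branch} gives $s'\in S$ with
\begin{equation}\label{eq:branch}
i\ell+2\delta\leq(s\cdot s')\leq i\ell+7\delta.
\end{equation}
Then $a(s')\in A_i(s)$, so $d(z,s')>(i+1)\ell$ as well.

By \eqref{eq:hyp} and \eqref{eq:branch}, both $A_{i+1}(s)$ and $A_{i+1}(s')$ are contained in $A_i(s)$. They are also disjoint. Indeed, suppose that $a(u)=a(u')=a$, where $(s\cdot u)$ and $(s'\cdot u')$ are at least $(i+1)\ell$. Then $(u\cdot u')\geq d(z,a)>(i+1)\ell$ by \eqref{eq:deep}, and two applications of \eqref{eq:hyp} give $(s\cdot s')\geq i\ell+8\delta$, contrary to \eqref{eq:branch}. One of the two sets therefore has $\mu<2^{-i-2}$, so one of $(i+1,s)$ and $(i+1,s')$ is light. This contradicts the maximality of $i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:intersection}}
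Theorem~\ref{thm:intersection} follows from Corollary~\ref{cor:union} and the next proposition.

\begin{proposition}\label{prop:morse}
Let $H$ be a hyperbolic subgroup of a finitely generated group $G$, and let $K\leq G$ be a Morse subgroup. Then $L=H\cap K$ is cluster-convex in $H$.
\end{proposition}
\begin{proof}
Choose a finite generating set of $G$ that contains $\Sigma$, so that $d_G\leq d$ on $H$. Choose $b>1$ such that every ball of radius $t$ in $G$ has at most $b^t$ elements, and choose $0<\varepsilon<1$ such that
\[\theta:=b^{2\varepsilon}\,2^{-1/\ell}<1.\]
Let $\pi$ and $\rho$ be as in Theorem~\ref{thm:ACGH}. Given an $L$-finite subset of $H$, choose an integer $r\geq1$ such that $d_G(\cdot,K)\leq r$ on this subset and $\rho(t)\leq\varepsilon t$ for all $t\geq r$.

Let $S$ be a cluster in the given subset, and let $z\in\Hull(S)$ satisfy $m:=d_G(z,K)>r$. We will bound $m$ independently of $S$ and $z$. For each $s\in S$ choose a geodesic in $\Gamma$ from $z$ to $s$, and let $a(s)$ be its first vertex with $d_G(a(s),K)=r$.

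Fix $a=a(s)$ and let $n=d(z,a)$, so $n\geq m-r$. Define vertices $z=y_0,y_1,\dots,y_j=a$ along the chosen geodesic by taking $y_{i+1}$ to be $d_G(y_i,K)$ steps after $y_i$, or to be $a$ if fewer steps than this remain. Each $y_i$ has $d_G(y_i,K)\geq r$, so
\[d_G(\pi(y_i),\pi(y_{i+1}))\leq\varepsilon\, d_G(y_i,K).\]
The numbers $d_G(y_i,K)$ for $i<j-1$ sum to at most $n$, and $d_G(y_{j-1},K)\leq n+r$. Hence
\[d_G(\pi(z),a)\leq\varepsilon(2n+r)+r\leq2\varepsilon n+2r.\]
It follows that at most $b^{2\varepsilon n+2r}$ distinct vertices $a(s)$ lie at distance $n$ from $z$ in $\Gamma$. By Lemma~\ref{lem:kraft},
\[\frac12\leq\sum_{n\geq m-r}b^{2\varepsilon n+2r}\,2^{-n/\ell}=\frac{b^{2r}\,\theta^{m-r}}{1-\theta},\]
which bounds $m$.

The hulls of all our clusters therefore lie in finitely many sets of the form $H\cap Kg$. Each of these is empty or a right coset of $L$, so $L$ is cluster-convex.
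\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We treat cube complexes first. In the Dunwoody--Sageev resolution the preimage of a hyperplane is divided into its connected components. We divide it into blocks instead.

\begin{proposition}\label{prop:cube}
Let a hyperbolic group $H$ act properly on a locally finite CAT(0) cube complex $X$. If every hyperplane stabiliser is cluster-convex, then $H$ is cubulated.
\end{proposition}
\begin{proof}
Fix a vertex $o\in X$ and an integer $\lambda\geq1$ with $d_X(o,\sigma o)\leq\lambda$ for all $\sigma\in\Sigma$. For a hyperplane $W$, call an edge $xy$ of $\Gamma$ a \emph{$W$-edge} if $W$ separates $xo$ from $yo$, and let $S_W$ be the set of endpoints of $W$-edges. We have $S_{hW}=hS_W$, and only finitely many hyperplanes $W$ have $1\in S_W$. Thus $x^{-1}W$ takes finitely many values as $x$ ranges over $S_W$, and $S_W$ is $\Stab_H(W)$-finite. For the same reason there are finitely many $H$-orbits of pairs $(W,B)$ with $B$ a block of $S_W$.

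Fix such a pair. The two endpoints of a $W$-edge lie in the same block. A triangle of $\Gamma$ has either no $W$-edges or exactly two, and in the second case all three of its vertices lie in the same block. Hence the indicator function of the $W$-edges with endpoints in $B$ sums to zero on every triangle. By ($*$) there is a unique wall $\omega(W,B)$ crossed by exactly these edges. By Lemma~\ref{lem:blocks}, the stabiliser of $(W,B)$ is quasi-convex and has finitely many orbits on these edges. The walls $\omega(W,B)$ therefore satisfy the hypotheses of Theorem~\ref{thm:sageev}, and $H$ acts cocompactly on the dual cube complex.

It remains to check properness. If $W$ separates $o$ from $ho$, then a path in $\Gamma$ from $1$ to $h$ contains an odd number of $W$-edges. It therefore contains an odd number with endpoints in some block $B$, and $\omega(W,B)$ separates $1$ from $h$. A given wall arises from at most $\lambda$ hyperplanes, since each edge of $\Gamma$ is a $W$-edge for at most $\lambda$ choices of $W$. So at least $d_X(o,ho)/\lambda$ walls separate $1$ from $h$. This tends to infinity with $d(1,h)$, as $X$ is locally finite and the action on $X$ is proper.
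\end{proof}

For trees we must also ensure that the new walls do not cross. We do this by choosing carefully among the geometric approximations of Levitt and Paulin \cite{LevittPaulin97}, whose construction we include.

\begin{proposition}\label{prop:tree}
Let a hyperbolic group $H$ act on a tree $T$ with cluster-convex edge stabilisers. Then there is a quasi-convex splitting $T'$ of $H$ and an equivariant graph morphism $T'\to T$. If the action on $T$ is minimal then $T'$ dominates $T$.
\end{proposition}
\begin{proof}
Fix a vertex $v\in T$, and let $D_0$ be the subtree spanned by $v$ and the vertices $\sigma v$ for $\sigma\in\Sigma$. For an edge $e$ of $T$ put $S_e=\{x\in H:e\subseteq xD_0\}$. Then $S_{he}=hS_e$, and $S_e$ is $\Stab_H(e)$-finite because $D_0$ is finite. By Lemma~\ref{lem:blocks} the set $S_e^+$ is also $\Stab_H(e)$-finite.

Let $\mathcal E=\{e:1\in S_e^+\}$. This set contains the edges of $D_0$. It is finite, since each of its members has the form $h^{-1}e_0$ with $e_0$ an edge of $D_0$ and $h\in S_{e_0}^+$. Let $D$ be the largest subtree of $T$ that contains $D_0$ and has all of its edges in $\mathcal E$. For a vertex or edge $c$ of $T$ put $U_c=\{x\in H:c\subseteq xD\}$. For each edge $e$ we have $S_e\subseteq U_e\subseteq S_e^+$, so Lemma~\ref{lem:blocks}(1) gives the following.
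\begin{itemize}
\item[($\dagger$)] If $C$ is a connected component of $U_e$, then $C\cap S_e$ lies in a single block of $S_e$.
\end{itemize}

Define a graph $T_D$ whose vertices and edges are the pairs $(c,C)$, where $c$ is a vertex or edge of $T$ and $C$ is a component of $U_c$. We write $(c,[x])$ for the pair with $x\in C$. If $e$ has endpoints $u$ and $u'$, then $(e,[x])$ has endpoints $(u,[x])$ and $(u',[x])$. The group $H$ acts on $T_D$ with finitely many orbits of edges, and $(c,C)\mapsto c$ is an equivariant graph morphism to $T$.

For each $x\in H$ the map $c\mapsto(c,[x])$ lifts $xD$ to a subtree of $T_D$, and these lifts cover $T_D$. Let $\Delta_x$ be the lift of $xD_0$. If $x$ and $y$ are adjacent then $\Delta_x$ and $\Delta_y$ share the vertex $(yv,[y])$. Hence $T_D$ is connected.

\begin{claim}\label{claim:tree}
The graph $T_D$ is a tree.
\end{claim}

We show that each edge $(e,C)$ is separating. For an edge $xy$ of $\Gamma$, put $\gamma(xy)=1$ if $e$ separates $xv$ from $yv$ and $x,y\in C$, and put $\gamma(xy)=0$ otherwise. If $e$ separates $xv$ from $yv$ then $x$ and $y$ both lie in $U_e$, and so in the same component. As in Proposition~\ref{prop:cube}, it follows that $\gamma$ sums to zero on triangles, so $\gamma(xy)=\chi(x)+\chi(y)$ for some $\chi\colon H\to\Z/2$.

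For a vertex $u$ of $T$, put $\alpha(x,u)=1$ if $x\in C$ and $e$ separates $xv$ from $u$, and put $\alpha(x,u)=0$ otherwise. If $x,y\in U_u$ are adjacent then
\[\alpha(x,u)+\alpha(y,u)=\gamma(xy)\quad\text{in }\Z/2.\]
Indeed, all three terms vanish unless $e$ lies in the subtree spanned by $xv$, $yv$ and $u$. That subtree lies in $xD\cap yD$, so in this case $x$ and $y$ lie in the same component of $U_e$. If the component is not $C$ then all terms vanish again, and if it is $C$ then exactly two of them equal $1$.

Consequently $(u,[x])\mapsto\chi(x)+\alpha(x,u)$ is a well defined function on the vertices of $T_D$. It differs on the two ends of an edge $(e',[x])$ exactly when $e'=e$ and $x\in C$. Thus $(e,C)$ is separating, and the claim is proved.

\begin{claim}\label{claim:closed}
For every edge $(e,C)$ of $T_D$ we have $\Hull(C\cap S_e)\subseteq C$.
\end{claim}

Let $s,s'\in C\cap S_e$ and let $[s,s']$ be a geodesic in $\Gamma$. As $[s,s']$ is connected, it suffices to show that each of its vertices lies in $U_e$. After translating we may assume that the vertex in question is $1$, and we must show that $e\subseteq D$. By maximality of $D$ it is enough to show that $e'\in\mathcal E$ for each edge $e'$ of the geodesic in $T$ that starts at $v$ and ends with $e$.

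The geodesic in $T_D$ that starts at $(v,[1])$ and ends with $(e,C)$ maps to an edge path in $T$ that starts at $v$ and traverses $e$. It therefore contains an edge of the form $(e',C')$. The union of the subtrees $\Delta_x$, for $x$ on the segment of $[s,s']$ from $1$ to $s$, is connected and contains both $(v,[1])$ and $(e,C)$. By Claim~\ref{claim:tree} it contains $(e',C')$, so this segment has a vertex $t\in C'\cap S_{e'}$. In the same way, the segment from $1$ to $s'$ has a vertex $t'\in C'\cap S_{e'}$. By ($\dagger$), $t$ and $t'$ lie in the same block of $S_{e'}$. Since $1$ lies on a geodesic between them, we have $1\in S_{e'}^+$, which proves the claim.

Finally let $T'=\bigcup_{x\in H}\Delta_x$. This is an invariant subtree of $T_D$, and each of its edges $(e,C)$ has $C\cap S_e\neq\emptyset$. Let $Q$ be the stabiliser of such an edge. For $x\in C$ the edge $x^{-1}e$ lies in the finite tree $D$, and if $x^{-1}e=y^{-1}e$ with $x,y\in C$ then $yx^{-1}\in Q$. So $C$ is $Q$-finite. As $Q$ preserves $C\cap S_e$, it is quasi-convex by Claim~\ref{claim:closed} and Lemma~\ref{lem:qc}. The image of $T'$ in $T$ is an invariant subtree, so it is all of $T$ when the action is minimal.
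\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), let $G$ act properly and cocompactly on a CAT(0) cube complex $X$, which is then locally finite. The stabiliser in $G$ of a hyperplane acts cocompactly on its convex carrier, so it is quasi-convex in $G$. The stabilisers in $H$ are therefore cluster-convex by Proposition~\ref{prop:morse}, and $H$ is cubulated by Proposition~\ref{prop:cube}. If $G$ is virtually compact special then it has a cubulated subgroup $G'$ of finite index. Then $H\cap G'$ is cubulated, and $H$ is virtually compact special by Theorem~\ref{thm:agol}.

In (b), the edge stabilisers in $H$ are cluster-convex by Proposition~\ref{prop:morse}, so Proposition~\ref{prop:tree} applies.

We prove (c) by induction on $n$, the case $n=0$ being immediate. Apply Propositions~\ref{prop:morse} and~\ref{prop:tree} to the action of $H$ on the first tree $T$ of the hierarchy for $G$. The vertex stabilisers of the resulting quasi-convex splitting of $H$ are hyperbolic by Lemma~\ref{lem:bowditch}, and each is contained in the stabiliser in $G$ of a vertex of $T$. By induction they have quasi-convex hierarchies of length at most $n-1$.
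\end{proof}

\subsection{Proof of Theorem~\ref{thm:acyl}}
In the setting of Theorem~\ref{thm:acyl} the hyperplanes need not be Morse, so the proof of Proposition~\ref{prop:morse} does not apply. We replace it with a maximum principle. The theorem follows from the next proposition, together with Proposition~\ref{prop:cube}, Theorem~\ref{thm:agol} and Corollary~\ref{cor:union}.

\begin{proposition}\label{prop:acyl}
Let a hyperbolic group $H$ act on a uniformly locally finite CAT(0) cube complex $X$, and assume that the action is almost acylindrical on hyperplanes. Then every hyperplane stabiliser is cluster-convex.
\end{proposition}
\begin{proof}
Let $q$ bound the vertex degrees of $X$, let $k$ be as in Definition~\ref{def:acyl}, and put $\kappa=k+1$. Fix a vertex $o$ and an integer $\lambda\geq1$ with $d_X(o,\sigma o)\leq\lambda$ for all $\sigma\in\Sigma$. Acylindricity enters only through the following count.

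\begin{claim}\label{claim:count}
There is $M>1$ with the following property. If $W$ and $W'$ are hyperplanes separated by at least $k$ hyperplanes, and $z\in H$, $n\geq1$ and $r\geq0$, then at most $M^{r+1}n$ elements $x\in H$ satisfy
\[d(z,x)\leq n,\qquad d_X(xo,W)\leq r,\qquad d_X(xo,W')\leq r.\]
\end{claim}

For such $x$ the pair $(x^{-1}W,x^{-1}W')$ takes at most $(q+1)^{2r+2}$ values. If $x$ and $y$ give the same pair, then $x^{-1}y$ has length at most $2n$ and lies in the common stabiliser of that pair, which is elementary. The claim now follows from Lemma~\ref{lem:elementary}.

For a positive integer $p$ set
\[n=p^3,\qquad j=2\kappa p^2,\qquad r_1=\lambda(p+1),\qquad r_2=q(2j+\kappa)+\lambda\delta.\]
As $r_1$ is linear in $p$ and $r_2$ is quadratic, we may fix $p$ so large that $n\geq q(j+\kappa)$ and
\begin{equation}\label{eq:small}
qp^2M^{r_1+1}n\,2^{-p^2/(\lambda\ell)}+M^{r_2+1}n\,2^{-n/\ell}<\frac12.
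\end{equation}

Let $Y$ be a hyperplane with stabiliser $L$, and define $f(x)=d_X(xo,Y)$ for $x\in H$. This function is $L$-invariant and $\lambda$-Lipschitz. Its sublevel sets are $L$-finite, since $x^{-1}Y$ takes finitely many values when $f(x)$ is bounded. It therefore suffices to prove that every cluster $S$ satisfies
\[\max_{\Hull(S)}f\leq\max_Sf+\lambda n.\]
Suppose that this fails, and let $z$ maximise $f$ on the finite set $\Hull(S)$. Then $f(z)>n$, and $d(z,s)>n$ for all $s\in S$.

Let $\mathcal W$ be the set of the $f(z)$ hyperplanes that separate $zo$ from $Y$. Order it by declaring $W<W'$ when $W$ separates $zo$ from $W'$. Incomparable members cross, so by Dilworth's theorem $\mathcal W$ can be partitioned into at most $q$ chains. We fix such a partition and list each chain as $W_1<W_2<\cdots$. If $W_i$ separates a vertex from $zo$ then so does every earlier member of its chain. Moreover, $W_i$ and $W_{i+\kappa}$ are separated by at least $k$ hyperplanes.

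For each $s\in S$ choose a geodesic $z=x_0,x_1,x_2,\dots$ from $z$ to $s$. We select a vertex $a(s)$ on it according to two cases.

\medskip\noindent\emph{Case 1: in some chain, $W_j$ exists and separates $x_no$ from $zo$.} For $p^2\leq i\leq2p^2$, let $t_i$ be the least $t$ such that the member $W_{i\kappa}$ of this chain separates $x_to$ from $zo$. The sequence $t_i$ is non-decreasing and lies between $p^2/\lambda$ and $n$, so $t_{i+1}-t_i\leq p$ for some $i<2p^2$. Put $a(s)=x_{t_i}$. Then $a(s)o$ is within $r_1$ of both $W_{i\kappa}$ and $W_{(i+1)\kappa}$.

There are at most $qp^2$ choices for the chain and the index $i$. By Claim~\ref{claim:count}, this case produces at most $qp^2M^{r_1+1}n$ distinct vertices, each at distance at least $p^2/\lambda$ from $z$.

\medskip\noindent\emph{Case 2: no such chain exists.} Put $a(s)=x_n$. We will show that $x_no$ is close to a pair of hyperplanes that does not depend on $s$. Fix a shortest path from $zo$ to the carrier of $Y$. It has length $f(z)\geq q(j+\kappa)$ and crosses each chain in increasing order, so its first $q(j+\kappa)$ edges cross the first $j+\kappa$ members of some chain. Fix such a chain, and let $W$ be either of its members $W_j$ and $W_{j+\kappa}$. Then $d_X(zo,W)\leq q(j+\kappa)$. By the assumption of this case, $W$ separates $x_no$ from $Y$.

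The point $z$ lies on a geodesic between points $b,b'\in S$. In the resulting triangle with vertices $z$, $b$ and $s$, the two sides at $b$ lie in $\Hull(S)$. Hence $x_n$ is within $\delta$ of $\Hull(S)$, and $f(x_n)\leq f(z)+\lambda\delta$ by the choice of $z$. All but at most $qj$ members of $\mathcal W$ separate $x_no$ from $Y$. It follows that at most $qj+\lambda\delta$ hyperplanes outside $\mathcal W$ do so.

Now let $V$ be a hyperplane that separates $x_no$ from $W$. Since $W$ separates $x_no$ from $Y$, the hyperplanes $W$ and $Y$ lie on the same side of $V$. So $V$ separates $x_no$ from $Y$, and if $V\in\mathcal W$ then it also separates $zo$ from $W$. Therefore
\[d_X(x_no,W)\leq d_X(zo,W)+qj+\lambda\delta\leq r_2.\]
By Claim~\ref{claim:count} applied to $W_j$ and $W_{j+\kappa}$, this case produces at most $M^{r_2+1}n$ distinct vertices, each at distance $n$ from $z$.

\medskip
Combining the two cases, the sum in Lemma~\ref{lem:kraft} is at most the left hand side of \eqref{eq:small}. This is a contradiction.
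\end{proof}

\subsection{Applications}
We now deduce the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
The group $H$ is hyperbolic, and it is virtually compact special by Theorem~\ref{thm:main}(a). Such groups are conjugacy separable \cite{MinasyanZalesskii16}, and their quasi-convex subgroups are separable \cite{HaglundWise08}. For the last statement, Gersten's theorem \cite[Theorem~5.4]{Gersten96} says that finitely presented subgroups of hyperbolic groups of cohomological dimension at most two are hyperbolic. Applying it in a finite index subgroup of $G$, we see that every finitely presented subgroup of $G$ is hyperbolic, so Theorem~\ref{thm:main}(a) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cases}]
In each case $H$ acts properly on a uniformly locally finite CAT(0) cube complex, so by Theorem~\ref{thm:acyl} we need only check Definition~\ref{def:acyl}. Let $W$ and $W'$ be hyperplanes separated by at least $k$ hyperplanes, and let $E$ be their common stabiliser in $H$.

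In (a), the carriers of $W$ and $W'$ are convex subsets of a hyperbolic space at distance at least $k$. If $k$ is large in terms of the hyperbolicity constant, then the nearest point projection of one to the other is bounded. So $E$ preserves a non-empty finite set of vertices, and is finite.

For the other cases, note that $E$ permutes the finitely many hyperplanes that separate $W$ from $W'$, so a finite index subgroup $E'$ preserves each of them. There are finitely many orbits of hyperplanes, under $H$ in (b) and under the ambient group $G$ in (c). By taking $k$ large we may therefore ensure that $E'$ preserves any prescribed number of hyperplanes in a single orbit. In (b) this makes $E'$ finite.

In (c), the hyperplane stabilisers in $G$ are undistorted, hence relatively quasi-convex \cite[Theorem~1.5]{Hruska10}. By \cite[Theorem~1.4]{HruskaWise09}, the conjugates of such a subgroup given by sufficiently many distinct cosets have finite or parabolic intersection. So $E'$ is a virtually abelian subgroup of the hyperbolic group $H$, and $E$ is elementary.
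\end{proof}

The argument for (a) applies in particular to any proper cocompact action of a hyperbolic group, which justifies the remark after Theorem~\ref{thm:acyl}.

\subsection{Relaxing the Hypotheses}\label{sec:relax}
In Theorem~\ref{thm:main}(a) it is not enough for $H$ to be finitely generated. The Rips construction \cite{Rips82} gives finitely generated subgroups of $C'(1/6)$ groups that are not finitely presented, and the ambient groups are cubulated \cite{Wise04}. In Theorem~\ref{thm:intersection} the ascending union need not stabilise, as the intersections in \cite[Example~3.9]{Cohen} are infinitely generated. The next example shows that the Morse and acylindricity hypotheses cannot simply be dropped from our two criteria for cluster-convexity.

\begin{example}
Let $H$ be the fundamental group of a closed hyperbolic $3$-manifold that fibres over the circle, and let $\phi\colon H\to\Z$ be the associated map. Its kernel $F$ is finitely generated and not quasi-convex, so it is not cluster-convex by Corollary~\ref{cor:union}. Embed $H$ in $G=H\times\Z$ as the graph of $\phi$. Its intersection with the retract $K=H\times\{0\}$ is $F$, so ``Morse'' cannot be replaced by ``undistorted'' in Theorem~\ref{thm:intersection}.

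The group $H$ also acts properly and cocompactly on a CAT(0) cube complex $X$ \cite{BergeronWise12}. Using $\phi$, it acts properly on the uniformly locally finite complex $X\times\mathbb{R}$, and the stabiliser of the hyperplane $X\times\{1/2\}$ is $F$.
\end{example}

In this example the hyperplanes with bad stabilisers can be discarded. We do not know whether they can always be discarded or replaced, and so we close with the following case of Question~\ref{q:JW}.

\begin{question}
Is every hyperbolic subgroup of a right-angled Artin group cubulated?
\end{question}

\end{document}
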